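\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks,citecolor=cyan]{hyperref}

\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\lspan}{span}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\free}[1]{\mathcal{F}(#1)}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\set}[1]{\left\{#1\right\}}
\newcommand{\wt}[1]{\widetilde{#1}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bl}{\mathbf{l}}
\newcommand{\ba}{\boldsymbol{\alpha}}
\newcommand{\bb}{\boldsymbol{\beta}}
\newcommand{\bg}{\boldsymbol{\gamma}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
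\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{De Leeuw representations and the separable complementation property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every uncountable cardinal $\lambda$ we construct a metric space $M$ of density $\lambda$ whose Lipschitz-free space $\mathcal{F}(M)$ has a separable subspace lying in no complemented subspace, and in no uniform retract, of density less than $\lambda$. In particular, there are Lipschitz-free spaces that fail the separable complementation property and the Plichko property, and Banach spaces that fail the analogous property for Lipschitz retracts. This answers questions of H\'ajek and Quilis. For $\lambda>\mathfrak{c}$, it answers in ZFC a question of Johnson and Lindenstrauss from 1974. The proof uses De Leeuw representations to measure how an element of $\mathcal{F}(M)$ is distributed along a well-founded tree. We also show that $\mathcal{F}(\ell_\infty(\omega_2))$, and consistently $\mathcal{F}(\ell_\infty)$, embeds into no Plichko space.
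\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background and preliminaries}

All Banach spaces in this paper are real. Let $(M,d)$ be a complete metric space with base point $0$, and let $\Lip_0(M)$ be the Banach space of Lipschitz functions on $M$ that vanish at $0$. The evaluations $\delta(x)$, $x\in M$, span a closed subspace $\free{M}$ of $\Lip_0(M)^*$, called the \emph{Lipschitz-free space} over $M$. The map $\delta$ is an isometry. Each Lipschitz map $g$ from $M$ to a Banach space with $g(0)=0$ induces an operator $\widehat g$ on $\free{M}$ such that $\widehat g\circ\delta=g$ and $\norm{\widehat g}=\Lip(g)$. If $0\in N\subset M$, we regard $\free{N}$ as a subspace of $\free{M}$. These facts can be found in \cite{GK,Weaver}.

A Banach space has the \emph{separable complementation property} (SCP) if each of its separable subspaces lies in a separable complemented subspace. This holds for all reflexive spaces and, more generally, for all Plichko spaces (defined in Section \ref{sec:linfty}), but not for $\ell_\infty$. We are concerned with three questions about this property. The first was asked by Johnson and Lindenstrauss \cite{JL}, and the other two come from the work of H\'ajek and Quilis \cite{HQ1}.
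\begin{enumerate}[label={\upshape(Q\arabic*)}]
\item\label{Q1} Does every separable subspace of a Banach space lie in a complemented subspace of density at most $\mathfrak{c}$?
\item\label{Q2} Does every Lipschitz-free space have the SCP? Is every such space Plichko?
\item\label{Q3} Does every separable subspace of a Banach space lie in a separable Lipschitz retract?
\end{enumerate}

Question \ref{Q1} has a positive answer for dual spaces \cite{HM}. Koszmider obtained a consistent counterexample by forcing \cite{Koszmider}. Assuming the generalised continuum hypothesis, Koszmider, Shelah and \'Swi\k{e}tek built indecomposable spaces of arbitrarily large density \cite{KSS}, which are also counterexamples. We know of no earlier counterexample in ZFC.

Regarding \ref{Q2} and \ref{Q3}, it is shown in \cite{HQ1} that $\free{X}$ is Plichko whenever the Banach space $X$ is. There are complete metric spaces without non-trivial separable Lipschitz retracts \cite{HQ2}, but a projection on $\free{M}$ need not come from a retraction on $M$, so these examples decide neither question. The closest negative result that we know is due to Guirao, Montesinos and Quilis \cite{GMQ}: $\free{\ell_\infty}$ is not $r$-Plichko for $r<2$.

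Our main theorem, proved in ZFC, answers all three questions in the negative.

\begin{theorem}\label{th:main}
Let $\lambda$ be an uncountable cardinal. There exist a complete metric space $M$ of density $\lambda$ and a separable set $N\subset M$, containing $0$, with the following property: if $R:\free{M}\to\free{M}$ is uniformly continuous and fixes every point of $\free{N}$, then the range of $R$ has density $\lambda$. Moreover, $M$ can be chosen to be uniformly discrete, or to be a Banach space.
\end{theorem}

We describe arbitrary elements of $\free{M}$ by means of representations studied in the work of Aliaga, Perneck\'a and Smith \cite{APS1,APS2}. Put $\wt M=\set{(x,y)\in M\times M: x\neq y}$. A Radon measure $\mu$ on $\beta\wt M$ is a \emph{De Leeuw representation} of $m\in\Lip_0(M)^*$ if $\langle f,m\rangle=\int\Phi f\,d\mu$ for all $f\in\Lip_0(M)$. Here $\Phi f$ is the continuous extension of $(x,y)\mapsto (f(x)-f(y))/d(x,y)$. In \cite{APS2}, functionals are located by means of the coordinates of the points that carry their representations, and L-projections are obtained by restricting the representations to suitable sets. The local masses of Section \ref{sec:mass} involve a similar restriction, to many disjoint sets at once.

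Only the elementary part of the theory is required. Given $m\in\free{M}$, write $\mathcal{R}(m)$ for the set of its De Leeuw representations that are concentrated on $\wt M$. Part (a) below is \cite[Proposition 2.6]{APS1}. Part (b) is the standard expansion of $m$ as a series of molecules.

\begin{proposition}\label{pr:deleeuw}
Let $m\in\free{M}$.
\begin{enumerate}[label={\upshape(\alph*)}]
\item If $\mu\in\mathcal{R}(m)$, then $m=\int_{\wt M}\frac{\delta(x)-\delta(y)}{d(x,y)}\,d\mu(x,y)$ as a Bochner integral.
\item $\norm{m}=\inf\set{\norm{\mu}:\mu\in\mathcal{R}(m)}$.
\end{enumerate}
\end{proposition}

We also need a classical linearisation theorem.

\begin{theorem}[{\cite{Lindenstrauss}; see \cite[Corollary 7.3]{BL}}]\label{th:lind}
If a reflexive subspace $E$ of a Banach space $X$ is a Lipschitz retract of $X$, then $E$ is complemented in $X$.
\end{theorem}

Finally, a map $F$ between metric spaces is \emph{coarse Lipschitz} if there is $L>0$ such that $d(F(x),F(y))\leq Ld(x,y)+L$ for all $x,y$. Every uniformly continuous map defined on a Banach space is coarse Lipschitz \cite[Proposition 1.11]{BL}.

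\subsection{Plan of the paper}

In Section \ref{sec:mass}, we use De Leeuw representations to define the mass of an element of $\free{M}$ on an open set. In Section \ref{sec:tree}, we construct $M$ by gluing subspaces of a separable Banach space $Z$ along a well-founded tree. We show that a map on $M$ with small range gives rise to a map on all of $Z$, as if the tree had an infinite branch. This is an ordinal index argument in the spirit of Bourgain \cite{Bourgain}.

In Section \ref{sec:concentration}, we prove that no such map on $Z$ can take values in $\free{M}$. Here we combine the local masses with Kalton's interlacing graphs \cite{Kalton07} to produce a projection onto an uncomplemented subspace. Badly complemented subspaces also serve as the obstruction in the recent work of C\'uth and Kalenda \cite{CK} on the position of $\free{X}$ in its bidual. Theorem \ref{th:main} is deduced in Section \ref{sec:main}. Section \ref{sec:linfty} is independent of the others and treats the free spaces over $\ell_\infty(\omega_2)$ and $\ell_\infty$.

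\section{The local mass of a functional}\label{sec:mass}

In this section, $M$ is an arbitrary complete pointed metric space. Given an open set $U\subset M$, let $[U]$ be the set of pairs in $\wt M$ with at least one coordinate in $U$.

\begin{definition}
The \emph{mass} of $m\in\free{M}$ on $U$ is
\[
\theta_U(m)=\inf\set{|\mu|([U]) : \mu\in\mathcal{R}(m)}.
\]
\end{definition}

Since sums and multiples of representations represent the corresponding sums and multiples, $\theta_U$ is a seminorm on $\free{M}$. The next lemma shows that a disjoint family of open sets yields a Lipschitz map from $\free{M}$ into an $\ell_1$-space, which controls the functions supported on that family.

\begin{lemma}\label{lm:mass}
Let $(U_i)_{i\in I}$ be pairwise disjoint open subsets of $M$, and let $m,m'\in\free{M}$.
\begin{enumerate}[label={\upshape(\alph*)}]
\item We have $\sum_i\theta_{U_i}(m)\leq 2\norm{m}$ and $\sum_i|\theta_{U_i}(m)-\theta_{U_i}(m')|\leq 2\norm{m-m'}$.
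\item Let $g$ be a Lipschitz map from $M$ to a Banach space that vanishes at $0$ and outside $\bigcup_iU_i$. If each $g_i=g\cdot\mathbf{1}_{U_i}$ is $1$-Lipschitz, then $\norm{\widehat g(m)}\leq\sum_i\theta_{U_i}(m)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Each pair belongs to at most two of the sets $[U_i]$. Thus $\sum_i|\mu|([U_i])\leq2\norm{\mu}$ for all $\mu\in\mathcal{R}(m)$, and the first inequality in (a) follows from Proposition \ref{pr:deleeuw} (b). The second follows by applying the first to $m-m'$.

To prove (b), let $\mu\in\mathcal{R}(m)$. By Proposition \ref{pr:deleeuw} (a),
\[
\widehat{g_i}(m)=\int_{\wt M}\frac{g_i(x)-g_i(y)}{d(x,y)}\,d\mu(x,y).
\]
The integrand has norm at most $1$ and vanishes outside $[U_i]$, so $\norm{\widehat{g_i}(m)}\leq\theta_{U_i}(m)$. By (a), the formula $m\mapsto\sum_i\widehat{g_i}(m)$ therefore defines a bounded operator. It agrees with $\widehat g$ on $\delta(M)$, hence everywhere.
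\end{proof}

\section{A metric space over a well-founded tree}\label{sec:tree}

\subsection{The construction}

Let $X=C[0,1]$ and let $E\subset X$ be a subspace isometric to $\ell_2$. As $X$ has the Dunford-Pettis property, $E$ is not complemented in $X$. Let $Z=c_0(X)$ be the separable Banach space of null sequences $z=(z(n))_{n\geq1}$ in $X$. For $j\geq1$ and $k\geq0$, put
\[
\rho_j(z)=\max_{n\geq j}\dist(z(n),E),\qquad Z_k=\set{z\in Z: z(n)\in E\text{ for all }n>k}.
\]
The functions $\rho_1\geq\rho_2\geq\cdots$ are $1$-Lipschitz, and $Z_k$ is the zero set of $\rho_{k+1}$. The subspaces $Z_k$ increase, their union is dense in $Z$, and $Z_0=c_0(E)$.

Fix an uncountable cardinal $\lambda$. Let $\TT$ be the tree of all finite, strictly decreasing sequences of ordinals below $\lambda$, ordered by extension. We write $|s|$ for the length of $s\in\TT$, $s|j$ for its initial segment of length $j$, and $\TT^+=\TT\setminus\set{\varnothing}$. Note that every chain in $\TT$ is finite.

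Let $(e_t)$ be the unit vector basis of $c_0(\TT^+)$. For $s\in\TT$, define
\[
\iota_s:Z_{|s|}\to Z\oplus_\infty c_0(\TT^+),\qquad \iota_s(z)=\Big(z,\ \sum_{j=1}^{|s|}\rho_j(z)\,e_{s|j}\Big).
\]
Each $\iota_s$ is a (non-linear) isometric embedding, and
\begin{equation}\label{eq:compatible}
\iota_s(z)=\iota_{s|k}(z)\qquad\text{whenever }k\leq|s|\text{ and }z\in Z_k.
\end{equation}
From now until the end of Section \ref{sec:main}, we set
\[
M=\bigcup_{s\in\TT}\iota_s(Z_{|s|}),\qquad N=\iota_\varnothing(Z_0),
\]
with the metric induced by the norm and the origin as base point. The set $N$ is separable.

\begin{lemma}
The space $M$ is complete and has density $\lambda$.
\end{lemma}

\begin{proof}
Every $(z,u)\in M$ satisfies the following closed conditions: $u\geq0$; $u(t)u(t')=0$ whenever $t,t'$ are incomparable; and $\sup_{|t|=j}u(t)=\rho_j(z)$ for all $j\geq1$. Conversely, suppose that $(z,u)$ satisfies them. The support of $u$ is a chain, so it is finite, and it contains a node of length $j$ exactly when $\rho_j(z)>0$. Since the $\rho_j$ decrease, the support consists of the non-empty initial segments of some $s\in\TT$. Then $z\in Z_{|s|}$ and $(z,u)=\iota_s(z)$. Hence $M$ is closed.

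The density of $M$ is at most $|\TT|=\lambda$. If $z\in Z_1$ and $\rho_1(z)=1$, then the points $\iota_{(\alpha)}(z)$, $\alpha<\lambda$, are at distance $1$ from each other, so the density equals $\lambda$.
\end{proof}

For $t\in\TT^+$, consider the open set $U_t=\set{(z,u)\in M:u(t)>0}$, and write $\theta_t$ for $\theta_{U_t}$. The sets $U_t$ and $U_{t'}$ are disjoint if $t$ and $t'$ are incomparable. Thus Lemma \ref{lm:mass} applies to every antichain in $\TT^+$.

A \emph{subtree} is a non-empty set $\Sc\subset\TT$ closed under initial segments. Its \emph{boundary} $\partial\Sc$ is the antichain formed by the nodes outside $\Sc$ whose immediate predecessor is in $\Sc$. For $n\geq1$, let $\pi_n:M\to X$ be the $1$-Lipschitz map $\pi_n(z,u)=z(n)$.

\begin{lemma}\label{lm:boundary}
Let $\Sc$ be a finite subtree and let $n>\max_{s\in\Sc}|s|$. Then
\[
\dist(\widehat{\pi_n}(m),E)\leq\sum_{t\in\partial\Sc}\theta_t(m),\qquad m\in\free{M}.
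\]
\end{lemma}

\begin{proof}
Let $q:X\to X/E$ be the quotient map and put $g=q\circ\pi_n$. The left-hand side equals $\norm{\widehat g(m)}$, so it suffices to check the hypotheses of Lemma \ref{lm:mass} (b). Observe that $|t|\leq n$ for all $t\in\partial\Sc$.

Suppose that $p=\iota_s(z)$ and $g(p)\neq0$. Then $z(n)\notin E$, so $|s|\geq n$ and $s\notin\Sc$. Hence some initial segment $t$ of $s$ belongs to $\partial\Sc$. As $\rho_{|t|}(z)\geq\rho_n(z)>0$, we have $p\in U_t$. Thus $g$ vanishes outside $\bigcup_{t\in\partial\Sc}U_t$.

Now let $t\in\partial\Sc$, $p=(z,u)\in U_t$ and $p'=(z',u')\in M\setminus U_t$. Then
\[
\norm{g(p)}\leq\rho_{|t|}(z)=u(t)=u(t)-u'(t)\leq d(p,p').
\]
Since $g$ is $1$-Lipschitz, it follows that $g\cdot\mathbf{1}_{U_t}$ is $1$-Lipschitz too.
\end{proof}

\subsection{Maps with small range}

An infinite branch of $\TT$ would give a copy of $Z$ in $M$ that extends $N$. There is no such branch, but a map whose range has small density behaves as though there were one.

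\begin{proposition}\label{pr:branch}
Let $Y$ be a Banach space, and let $F:M\to Y$ be a coarse Lipschitz map whose range has density less than $\lambda$. Then there is a coarse Lipschitz map $G:Z\to Y$ such that
\[
\sup_{z\in Z_0}\norm{G(z)-F(\iota_\varnothing(z))}<\infty .
\]
\end{proposition}

\begin{proof}
Let $L$ be a coarse Lipschitz constant for $F$. Fix a dense sequence $(z_k)_{k\geq1}$ in $Z$ with $z_k\in Z_k$, and a dense subset $D$ of $F(M)$ with $|D|<\lambda$. Then $\kappa=(|D|+\aleph_0)^+$ is a regular cardinal and $\kappa\leq\lambda$. To each $s\in\TT^+$, assign a colour $c(s)\in D$ such that
\[
\norm{c(s)-F(\iota_s(z_{|s|}))}\leq1.
\]

We construct $y_1,y_2,\ldots\in D$ so that the following holds for every $k\geq0$.
\begin{enumerate}
\item[$(*_k)$] For each $\beta<\kappa$ there is $s\in\TT$ of length $k$, all of whose entries exceed $\beta$, such that $c(s|i)=y_i$ for $1\leq i\leq k$.
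\end{enumerate}
The empty sequence witnesses $(*_0)$. Assume $(*_k)$ and choose a witness $s_\beta$ for each $\beta<\kappa$. The sequence $t_\beta$ obtained by appending $\beta$ to $s_\beta$ belongs to $\TT$. As $\kappa$ is regular and $|D|<\kappa$, there is $y_{k+1}\in D$ such that $c(t_\beta)=y_{k+1}$ for unboundedly many $\beta<\kappa$. These nodes $t_\beta$ witness $(*_{k+1})$.

Given $z\in Z$, choose $k(z)$ with $\norm{z-z_{k(z)}}\leq1$ and put $G(z)=y_{k(z)}$. Let $z,z'\in Z$, and write $i=k(z)$ and $j=k(z')$. Take a witness $s$ of $(*_{\max\set{i,j}})$. By \eqref{eq:compatible}, the points $y_i$ and $y_j$ are within distance $1$ of $F(\iota_s(z_i))$ and $F(\iota_s(z_j))$, respectively. Since $\iota_s$ is an isometry,
\[
\norm{G(z)-G(z')}\leq L\norm{z_i-z_j}+L+2\leq L\norm{z-z'}+3L+2.
\]
If $z\in Z_0$, then $\iota_\varnothing(z)=\iota_s(z)$, and therefore $\norm{G(z)-F(\iota_\varnothing(z))}\leq1+2L$.
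\end{proof}

\section{Concentration of mass on finite subtrees}\label{sec:concentration}

\subsection{Interlacing sequences}

Given $K\in\NN$, let $[\NN]^K$ be the set of increasing $K$-tuples $\bn=(n_1,\ldots,n_K)$ of positive integers. We say that $\bn$ and $\bl$ \emph{interlace} if $n_1<l_1<n_2<\cdots<n_K<l_K$. In this subsection, limits are taken along a fixed free ultrafilter on $\NN$, and $\lim_{\bn}$ stands for $\lim_{n_1}\cdots\lim_{n_K}$.

The next lemma is a form of Kalton's concentration property for stable spaces \cite{Kalton07}. Its essential feature is that the bound does not depend on $K$. We include the short proof for $\ell_1$.

\begin{lemma}\label{lm:kalton}
Let $\phi:[\NN]^K\to\ell_1(I)$ be bounded, and suppose that $\norm{\phi(\bn)-\phi(\bl)}\leq2\eta$ whenever $\bn$ and $\bl$ interlace. Let $a\in\ell_1(I)$ be the coordinatewise limit $\lim_{\bn}\phi(\bn)$. Then $\lim_{\bn}\norm{\phi(\bn)-a}\leq\eta$.
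\end{lemma}

\begin{proof}
If a bounded sequence $(v_n)$ in $\ell_1(I)$ has coordinatewise limit $v$, then
\begin{equation}\label{eq:l1}
\lim_n\norm{v_n-w}=\lim_n\norm{v_n-v}+\norm{v-w},\qquad w\in\ell_1(I).
\end{equation}
This is clear when $v-w$ is finitely supported, and follows in general by approximation.

Put $\phi_K=\phi$ and, for $j=K,\ldots,1$, let $\phi_{j-1}(n_1,\ldots,n_{j-1})$ be the coordinatewise limit of $\phi_j(n_1,\ldots,n_j)$ in $n_j$. Thus $\phi_0=a$. Define
\begin{align*}
b_j&=\lim_{n_1}\cdots\lim_{n_j}\norm{\phi_j(n_1,\ldots,n_j)-\phi_{j-1}(n_1,\ldots,n_{j-1})},\\
c_j&=\lim_{n_1}\lim_{l_1}\cdots\lim_{n_j}\lim_{l_j}\norm{\phi_j(n_1,\ldots,n_j)-\phi_j(l_1,\ldots,l_j)},
\end{align*}
and $c_0=0$. Applying \eqref{eq:l1} in the variable $l_j$ and then in $n_j$ gives $c_j=2b_j+c_{j-1}$. By hypothesis $c_K\leq2\eta$, so $\sum_jb_j\leq\eta$. The triangle inequality yields $\lim_{\bn}\norm{\phi(\bn)-a}\leq\sum_jb_j$.
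\end{proof}

We now apply the lemma to the masses $\theta_t$. This is where we use the fact that $\TT$ is well-founded.

\begin{proposition}\label{pr:concentration}
Let $\Omega$ be a finite set and $\eta>0$. Let $m^x_{\bn}$, $x\in\Omega$, $\bn\in[\NN]^K$, be a bounded family in $\free{M}$ such that
\[
\sum_{x\in\Omega}\norm{m^x_{\bn}-m^x_{\bl}}\leq\eta\qquad\text{whenever $\bn$ and $\bl$ interlace.}
\]
Then there is $\bn\in[\NN]^K$ such that $\dist(\widehat{\pi_{n_1}}(m^x_{\bn}),E)\leq3\eta$ for all $x\in\Omega$.
\end{proposition}

\begin{proof}
For $t\in\TT^+$, put $\phi_t(\bn)=\sum_{x\in\Omega}\theta_t(m^x_{\bn})$ and $a_t=\lim_{\bn}\phi_t(\bn)$. Let $I\subset\TT^+$ be an antichain. By Lemma \ref{lm:mass} (a), the map $\bn\mapsto(\phi_t(\bn))_{t\in I}$ satisfies the hypotheses of Lemma \ref{lm:kalton}. Hence
\begin{equation}\label{eq:antichain}
\sum_{t\in I}a_t<\infty\qquad\text{and}\qquad\lim_{\bn}\sum_{t\in I}\phi_t(\bn)\leq\sum_{t\in I}a_t+\eta.
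\end{equation}

We define finite sets $\Sc_j$ of nodes of length $j$, starting with $\Sc_0=\set{\varnothing}$. Given $\Sc_j$, let $I_j$ be the antichain of all immediate successors of its elements. By \eqref{eq:antichain}, there is a finite, possibly empty, set $\Sc_{j+1}\subset I_j$ such that
\[
\sum_{t\in I_j\setminus\Sc_{j+1}}a_t\leq2^{-j-1}\eta.
\]
The subtree $\Sc=\bigcup_j\Sc_j$ has finite levels and no infinite branch, so it is finite by K\"onig's lemma. Its boundary is $\bigcup_j(I_j\setminus\Sc_{j+1})$, and so $\sum_{t\in\partial\Sc}a_t\leq\eta$.

Now \eqref{eq:antichain}, applied to $I=\partial\Sc$, gives $\lim_{\bn}\sum_{t\in\partial\Sc}\phi_t(\bn)\leq2\eta$. As the ultrafilter is free, we can choose $\bn$ with $n_1>\max_{s\in\Sc}|s|$ and $\sum_{t\in\partial\Sc}\phi_t(\bn)\leq3\eta$. Lemma \ref{lm:boundary} completes the proof.
\end{proof}

\subsection{An extension problem without solution}

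We are ready to show that the conclusion of Proposition \ref{pr:branch} cannot hold for maps that are close to $\delta$ on $N$.

\begin{proposition}\label{pr:noextension}
There is no coarse Lipschitz map $G:Z\to\free{M}$ such that
\[
\sup_{z\in Z_0}\norm{G(z)-\delta(\iota_\varnothing(z))}<\infty .
\]
\end{proposition}

\begin{proof}
Suppose that $G$ exists. Let $L>0$ be a coarse Lipschitz constant for $G$ that also bounds the supremum. We will construct an $L$-Lipschitz retraction of $X$ onto $E$, in contradiction with Theorem \ref{th:lind}.

Fix a finite set $\Omega\subset X$ containing $0$. Put $\eta=L\sum_{x\in\Omega}(\norm{x}+1)$, and choose $K\geq(L+8\eta)|\Omega|$. For $\bn\in[\NN]^K$, consider the finitely supported sequence
\[
w_{\bn}=\sum_{i=1}^K\mathbf{1}_{\set{1,\ldots,n_i}}.
\]
We have $\norm{w_{\bn}}_\infty=w_{\bn}(n_1)=K$. If $\bn$ and $\bl$ interlace, then $w_{\bl}-w_{\bn}$ is the sum of the indicators of the disjoint intervals $(n_i,l_i]$, so $\norm{w_{\bl}-w_{\bn}}_\infty=1$.

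Given $x\in\Omega$, let $x\otimes w_{\bn}\in Z$ be the sequence whose $n$th term is $w_{\bn}(n)x$, and put $m^x_{\bn}=G(x\otimes w_{\bn})$. This family is bounded, and $\norm{m^x_{\bn}-m^x_{\bl}}\leq L(\norm{x}+1)$ when $\bn$ and $\bl$ interlace. By Proposition \ref{pr:concentration}, there are $\bn\in[\NN]^K$ and points $r_\Omega(x)\in E$ such that
\[
\norm{Kr_\Omega(x)-\widehat{\pi_{n_1}}(m^x_{\bn})}\leq4\eta,\qquad x\in\Omega.
\]
For $x,x'\in\Omega$ we have $\|m^x_{\bn}-m^{x'}_{\bn}\|\leq LK\norm{x-x'}+L$. Since $\norm{\widehat{\pi_{n_1}}}\leq1$, the choice of $K$ gives
\begin{equation}\label{eq:r1}
\norm{r_\Omega(x)-r_\Omega(x')}\leq L\norm{x-x'}+1/|\Omega|,\qquad x,x'\in\Omega.
\end{equation}
If $x\in\Omega\cap E$, then $x\otimes w_{\bn}\in Z_0$ and $\pi_{n_1}(\iota_\varnothing(x\otimes w_{\bn}))=Kx$. Thus $\norm{\widehat{\pi_{n_1}}(m^x_{\bn})-Kx}\leq L$, and
\begin{equation}\label{eq:r2}
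\norm{r_\Omega(x)-x}\leq1/|\Omega|,\qquad x\in\Omega\cap E.
\end{equation}

Set $r_\Omega(x)=0$ for $x\notin\Omega$, and direct the sets $\Omega$ by inclusion. By \eqref{eq:r1} and \eqref{eq:r2}, we have $\norm{r_\Omega(x)}\leq L\norm{x}+2$ for all $x\in X$. As $E$ is reflexive, a subnet of $(r_\Omega)$ converges pointwise in the weak topology to a map $r:X\to E$. The norm is weakly lower semicontinuous, so $r$ is $L$-Lipschitz by \eqref{eq:r1} and fixes $E$ by \eqref{eq:r2}.
\end{proof}

\begin{remark}
Proposition \ref{pr:noextension} fails if $\free{M}$ is replaced by $\Lip_0(M)^*$. Indeed, let $s_k=(k-1,\ldots,1,0)$ and, for $z\in\bigcup_kZ_k$, let $G(z)$ be the weak$^*$ limit of $\delta(\iota_{s_k}(z))$ along a free ultrafilter. This map is $1$-Lipschitz, agrees with $\delta\circ\iota_\varnothing$ on $Z_0$, and extends continuously to $Z$. Its values lie in the copy of the Lipschitz realcompactification $M^{\mathcal R}$ in $\Lip_0(M)^*$ that is studied in \cite[Section 2.2]{APS2}. So the missing branch does exist in $M^{\mathcal R}$. What rules it out in $\free{M}$ is the existence of representations concentrated on $\wt M$, which we used in Lemma \ref{lm:mass}.
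\end{remark}

\section{Complemented subspaces and retracts}\label{sec:main}

Applying Propositions \ref{pr:branch} and \ref{pr:noextension} with $Y=\free{M}$ yields the following statement at once.

\begin{theorem}\label{th:coarse}
If $F:M\to\free{M}$ is coarse Lipschitz and $\sup_{p\in N}\norm{F(p)-\delta(p)}<\infty$, then the range of $F$ has density $\lambda$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{th:main}]
Let $R:\free{M}\to\free{M}$ be uniformly continuous and fix $\free{N}$ pointwise. Then $R$ is coarse Lipschitz, so Theorem \ref{th:coarse} applies to $F=R\circ\delta$. This proves the first assertion.

For a uniformly discrete example, take a maximal $1$-separated subset $N'$ of $N$ containing $0$, and extend it to a maximal $1$-separated subset $M'$ of $M$. Then $N'$ is countable and $|M'|\leq\lambda$. Choose $\sigma:M\to M'$ such that $d(\sigma(p),p)\leq1$ for all $p$ and $\sigma(N)\subset N'$. If $R:\free{M'}\to\free{M'}$ is uniformly continuous and fixes $\free{N'}$ pointwise, then Theorem \ref{th:coarse} applies to
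\[
F=R\circ\delta\circ\sigma:M\to\free{M'}\subset\free{M}.
\]
So the range of $R$ has density $\lambda$. Taking $R$ to be the identity shows that $|M'|=\lambda$.

Finally, consider the Banach space $W=\free{M}$, which has density $\lambda$, and its separable subset $N''=\delta(N)$. Let $\delta_W:W\to\free{W}$ be the canonical embedding, and let $B:\free{W}\to W$ be the operator induced by the identity on $W$. If $R:\free{W}\to\free{W}$ is uniformly continuous and fixes $\free{N''}$ pointwise, then Theorem \ref{th:coarse} applies to $F=B\circ R\circ\delta_W\circ\delta$. Hence the range of $R$ has density $\lambda$ in this case as well.
\end{proof}

Bounded projections and Lipschitz retractions are uniformly continuous. Taking $\lambda=\mathfrak{c}^+$ for (a) and $\lambda=\omega_1$ for (b) and (c), we obtain the answers to \ref{Q1}--\ref{Q3}.

\begin{corollary}\label{cor:answers}\leavevmode
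\begin{enumerate}[label={\upshape(\alph*)}]
\item There is a Banach space with a separable subspace that lies in no complemented subspace of density at most $\mathfrak{c}$.
\item There is a Lipschitz-free space of density $\omega_1$ that fails the SCP, and hence is not Plichko.
\item There is a Banach space of density $\omega_1$ with a separable subspace that lies in no separable Lipschitz retract, and indeed in no separable uniform retract.
\end{enumerate}
\end{corollary}

\begin{remark}
Free spaces over uniformly discrete metric spaces have the Schur and Radon-Nikod\'ym properties \cite[Proposition 4.4]{Kalton04}, so all three examples can be chosen to have both. Also, by Aharoni's theorem \cite{Aharoni}, the space $M$ of Section \ref{sec:tree} is bi-Lipschitz equivalent to a subset of $c_0(\lambda)$, whereas $\free{c_0(\lambda)}$ is Plichko by \cite{HQ1}. Thus neither property in \ref{Q2} is inherited when passing to subsets of a metric space.
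\end{remark}

\section{Free spaces over $\ell_\infty(\omega_2)$ and $\ell_\infty$}\label{sec:linfty}

A Banach space $V$ is \emph{$r$-Plichko} if it has a linearly dense subset $\Gamma$ such that the functionals vanishing at all but countably many points of $\Gamma$ form an $r$-norming subspace of $V^*$. It is \emph{Plichko} if this holds for some $r\geq1$.

Every space $\free{\ell_\infty(I)}$ has the SCP. Indeed, a separable subset of $\ell_\infty(I)$ lies in a separable closed unital subalgebra, and such a subalgebra is an absolute Lipschitz retract \cite[Theorem 1.6]{BL}. We now show that these free spaces can nevertheless fail the Plichko property in a strong way. Write $A\subsetneq^*B$ if $A\setminus B$ is finite and $B\setminus A$ is infinite.

\begin{theorem}\label{th:linfty}
The space $\ell_\infty(\omega_2)$ has no bi-Lipschitz embedding into a Plichko space, so $\free{\ell_\infty(\omega_2)}$ is not isomorphic to a subspace of one. The same holds for $\ell_\infty$ and $\free{\ell_\infty}$ if there is a $\subsetneq^*$-increasing sequence $(A_\alpha)_{\alpha<\omega_2}$ of subsets of $\NN$.
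\end{theorem}

Such a sequence exists if the bounding number $\mathfrak{b}$ exceeds $\omega_1$, for instance under Martin's axiom with $\mathfrak{c}>\omega_1$. A linear precursor of the theorem is Kalenda's result that $C[0,\omega_2]$ is not Plichko \cite{Kalenda}. Interlacing tuples of ordinals were used to obstruct non-linear embeddings in \cite{PHK,Kalton11}. The lemma below is a finite variant of an argument of Veli\v{c}kovi\'c \cite{Velickovic}. As usual, we identify an ordinal with the set of its predecessors.

\begin{lemma}\label{lm:fodor}
Let $H$ assign a countable subset of $\omega_2$ to each $\ba\in[\omega_2]^K$. Then there are $\ba,\bb\in[\omega_2]^K$ such that $\alpha_1<\beta_1<\cdots<\alpha_K<\beta_K$ and $H(\ba)\cap H(\bb)\subset\alpha_1$.
\end{lemma}

\begin{proof}
Let $S$ be the stationary set of ordinals below $\omega_2$ of cofinality $\omega_1$. For $\ba\in[S]^K$ and $i\leq K$, choose $\eta_i<\alpha_i$ with $H(\ba)\cap\alpha_i\subset\eta_i$. Choose also $\eta_{K+1}<\omega_2$ with $H(\ba)\subset\eta_{K+1}$.

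For fixed $\alpha_1,\ldots,\alpha_{K-1}$, Fodor's lemma gives a stationary set of values $\alpha_K$ on which $(\eta_1,\ldots,\eta_K)$ is constant. We regard this constant as a function of $\alpha_1,\ldots,\alpha_{K-1}$, apply Fodor's lemma to $(\eta_1,\ldots,\eta_{K-1})$ in the variable $\alpha_{K-1}$, and continue downwards. This produces stationary sets $S(\alpha_1,\ldots,\alpha_{i-1})$ such that, for tuples with $\alpha_i\in S(\alpha_1,\ldots,\alpha_{i-1})$ for all $i$, each $\eta_i$ depends only on $\alpha_1,\ldots,\alpha_{i-1}$. For these tuples,
\[
H(\ba)\subset\eta_1\cup\bigcup_{i=1}^K\big[\alpha_i,\eta_{i+1}(\alpha_1,\ldots,\alpha_i)\big).
\]
Now choose $\alpha_1,\beta_1,\alpha_2,\ldots,\beta_K$, in this order, from the appropriate stationary sets. Take each one above all earlier choices and above the right endpoints that they determine. The resulting $2K$ intervals are pairwise disjoint and lie above $\eta_1$. Thus $H(\ba)\cap H(\bb)\subset\eta_1\subset\alpha_1$.
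\end{proof}

\begin{proof}[Proof of Theorem \ref{th:linfty}]
We treat both cases together. For $\ell_\infty(\omega_2)$, let $A_\alpha=\alpha$ and $C=\set{0}$. For $\ell_\infty$, let $C$ be the set of finitely supported integer sequences. Given $\ba\in[\omega_2]^K$, consider the countable set $X_{\ba}=C+\sum_{i=1}^K\mathbf{1}_{A_{\alpha_i}}$. If $\ba$ and $\bb$ interlace, then $\norm{x-y}\leq1$ for some $x\in X_{\ba}$ and $y\in X_{\bb}$. If $\gamma_K<\alpha_1$, then $\norm{x-x'}\geq K$ for all $x\in X_{\ba}$ and $x'\in X_{\bg}$.

Suppose that $f$ maps the space in question into a Plichko space $V$, and that
\[
L^{-1}\norm{x-y}\leq\norm{f(x)-f(y)}\leq\norm{x-y}\quad\text{for all }x,y.
\]
Let $\Gamma$ witness that $V$ is Plichko. There is $r\geq1$ such that, for each $v\in V$, we can fix $v^*\in B_{V^*}$ with $\norm{v}\leq rv^*(v)$ whose support $\set{g\in\Gamma:v^*(g)\neq0}$ is countable. Choose $K>2L(r+1)$. For each $\ba\in[\omega_2]^K$, fix a countable set $\Gamma_{\ba}\subset\Gamma$ whose closed span contains $f(X_{\ba})$. If $v\in V$ is at distance less than $r+1$ from some set $f(X_{\bg})$, fix one such tuple and call it $\bg(v)$.

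Call a subset $H$ of the disjoint union $\omega_2\sqcup\Gamma$ \emph{saturated} if
\begin{enumerate}[label={\upshape(\roman*)}]
\item $H$ contains $\Gamma_{\ba}$ whenever it contains the entries of $\ba$; and
\item for every $v\in\lspan_\QQ(H\cap\Gamma)$, the set $H$ contains the support of $v^*$ and, if $\bg(v)$ is defined, the entries of $\bg(v)$.
\end{enumerate}
Intersections of saturated sets are saturated, and every finite set lies in a countable saturated set. If $H$ is saturated, $v\in\lspan_\QQ(H\cap\Gamma)$ and $v'\in\lspan(\Gamma\setminus H)$, then
\[
\norm{v}\leq rv^*(v)=rv^*(v+v')\leq r\norm{v+v'}.
\]
So there is a projection $P_H$ on $V$, of norm at most $r$, that fixes $\Gamma\cap H$ and annihilates $\Gamma\setminus H$.

Let $H_{\ba}$ be the smallest saturated set containing the entries of $\ba$. By Lemma \ref{lm:fodor}, there are interlacing $\ba,\bb$ such that $H=H_{\ba}\cap H_{\bb}$ contains no ordinal $\geq\alpha_1$. Pick $x\in X_{\ba}$ and $y\in X_{\bb}$ with $\norm{x-y}\leq1$. The projection $P_{H_{\ba}}$ fixes $f(x)$ and sends $f(y)$ into the closed span of $H\cap\Gamma$. Hence there is $v\in\lspan_\QQ(H\cap\Gamma)$ with $\norm{f(x)-v}<r+1$.

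It follows that $\bg=\bg(v)$ is defined and that its entries belong to $H$, so $\gamma_K<\alpha_1$. Choosing $x'\in X_{\bg}$ with $\norm{f(x')-v}<r+1$, we arrive at the contradiction
\[
K\leq\norm{x-x'}\leq L\norm{f(x)-f(x')}<2L(r+1).
\]
The statements about free spaces follow because $\delta$ is an isometry.
\end{proof}

Two questions are left open by our arguments. Theorem \ref{th:linfty} gives no information about $\ell_\infty$ under the continuum hypothesis. Also, the examples in \cite{Koszmider,KSS} have no small infinite-dimensional complemented subspaces at all, and Theorem \ref{th:main} does not provide that stronger property.

\begin{problem}\leavevmode
\begin{enumerate}[label={\upshape(\alph*)}]
\item Is $\free{\ell_\infty}$ Plichko under the continuum hypothesis?
\item Is there, in ZFC, an infinite-dimensional Banach space without infinite-dimensional complemented subspaces of density at most $\mathfrak{c}$?
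\end{enumerate}
\end{problem}

\begin{thebibliography}{99}

\bibitem{Aharoni} I. Aharoni, \emph{Every separable metric space is Lipschitz equivalent to a subset of $c_0^+$}, Israel J. Math. \textbf{19} (1974).

\bibitem{APS1} R. J. Aliaga, E. Perneck\'a and R. J. Smith, \emph{Convex integrals of molecules in Lipschitz-free spaces}, J. Funct. Anal. \textbf{287} (2024).

\bibitem{APS2} R. J. Aliaga, E. Perneck\'a and R. J. Smith, \emph{De Leeuw representations of functionals on Lipschitz spaces}, arXiv preprint (2024).

\bibitem{BL} Y. Benyamini and J. Lindenstrauss, \emph{Geometric nonlinear functional analysis, Vol. 1}, Amer. Math. Soc., 2000.

\bibitem{Bourgain} J. Bourgain, \emph{On separable Banach spaces, universal for all separable reflexive spaces}, Proc. Amer. Math. Soc. \textbf{79} (1980).

\bibitem{CK} M. C\'uth and O. F. K. Kalenda, \emph{Lipschitz-free spaces over separable Banach spaces and their complementability in the bidual}, arXiv:2610.21818.

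\bibitem{GK} G. Godefroy and N. J. Kalton, \emph{Lipschitz-free Banach spaces}, Studia Math. \textbf{159} (2003).

\bibitem{GMQ} A. J. Guirao, V. Montesinos and A. Quilis, \emph{On projectional skeletons and the Plichko property in Lipschitz-free Banach spaces}, Mediterr. J. Math. \textbf{20} (2023).

\bibitem{HQ1} P. H\'ajek and A. Quilis, \emph{Lipschitz retractions and complementation properties of Banach spaces}, J. Funct. Anal. \textbf{283} (2022).

\bibitem{HQ2} P. H\'ajek and A. Quilis, \emph{A complete metric space without non-trivial separable Lipschitz retracts}, J. Funct. Anal. \textbf{285} (2023).

\bibitem{HM} S. Heinrich and P. Mankiewicz, \emph{Applications of ultrapowers to the uniform and Lipschitz classification of Banach spaces}, Studia Math. \textbf{73} (1982).

\bibitem{JL} W. B. Johnson and J. Lindenstrauss, \emph{Some remarks on weakly compactly generated Banach spaces}, Israel J. Math. \textbf{17} (1974).

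\bibitem{Kalenda} O. F. K. Kalenda, \emph{M-bases in spaces of continuous functions on ordinals}, Colloq. Math. \textbf{92} (2002).

\bibitem{Kalton04} N. J. Kalton, \emph{Spaces of Lipschitz and H\"older functions and their applications}, Collect. Math. \textbf{55} (2004).

\bibitem{Kalton07} N. J. Kalton, \emph{Coarse and uniform embeddings into reflexive spaces}, Q. J. Math. \textbf{58} (2007).

\bibitem{Kalton11} N. J. Kalton, \emph{Lipschitz and uniform embeddings into $\ell_\infty$}, Fund. Math. \textbf{212} (2011).

\bibitem{Koszmider} P. Koszmider, \emph{A space $C(K)$ where all nontrivial complemented subspaces have big densities}, Studia Math. \textbf{168} (2005).

\bibitem{KSS} P. Koszmider, S. Shelah and M. \'Swi\k{e}tek, \emph{There is no bound on sizes of indecomposable Banach spaces}, Adv. Math. \textbf{323} (2018).

\bibitem{Lindenstrauss} J. Lindenstrauss, \emph{On nonlinear projections in Banach spaces}, Michigan Math. J. \textbf{11} (1964).

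\bibitem{PHK} J. Pelant, P. Holick\'y and O. F. K. Kalenda, \emph{$C(K)$ spaces which cannot be uniformly embedded into $c_0(\Gamma)$}, Fund. Math. \textbf{192} (2006).

\bibitem{Velickovic} B. Veli\v{c}kovi\'c, \emph{Forcing axioms and stationary sets}, Adv. Math. \textbf{94} (1992).

\bibitem{Weaver} N. Weaver, \emph{Lipschitz algebras}, 2nd ed., World Scientific, 2018.

\end{thebibliography}

\end{document}
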